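# The p-parity conjecture for abelian varieties over number fields at almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $p$-parity conjecture for every abelian variety over every number field, and for its orthogonal Artin twists, for all $p$ outside an explicit finite set. Consequently, finiteness of Tate–Shafarevich groups implies the parity conjecture for all abelian varieties. These results follow from a parity theorem for symplectic Galois representations of arbitrary dimension.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. Let $K'/K$ be a finite Galois extension and $\tau$ a self-dual representation of its Galois group. Write $\mathcal X_p(A/K')$ for the Pontryagin dual of the $p^\infty$-Selmer group, tensored with $\mathbb Q_p$. The $p$-parity conjecture [DD1, Conjectures 1.2a,b] predicts
$$(-1)^{\langle\tau,\mathcal X_p(A/K')\rangle}=w(A/K,\tau).\tag{1}$$

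**Theorem A.** *Let $\tau$ be orthogonal. Suppose that $p>4g[K:\mathbb Q]\dim\tau+2$, that $p$ is unramified in $K'$, and that $A$ has good reduction above $p$. Then (1) holds. In particular, $(-1)^{\dim\mathcal X_p(A/K)}=w(A/K)$ for all but finitely many $p$.*

**Corollary B.** *If $Ш(A/K)[p^\infty]$ is finite for one prime $p>4g[K:\mathbb Q]+2$ that is unramified in $K$ and of good reduction, then*
$$(-1)^{\operatorname{rk}A(K)}=w(A/K).$$
*If $Ш(A/K')$ is finite, then $(-1)^{\langle\tau,A(K')\otimes\mathbb C\rangle}=w(A/K,\tau)$ for every self-dual $\tau$.*

Call a $p$-adic Galois representation $V$ *symplectic* if it is equipped with an alternating isomorphism $V\cong V^*(1)$. We write $H^1_f$ for the Bloch–Kato Selmer group, and $h^0,h^1_f$ for dimensions.

**Theorem C.** *Let $V$ be a symplectic $p$-adic representation of $G_{\mathbb Q}$ of dimension $2n$, unramified almost everywhere and crystalline at $p$, with Hodge–Tate weights in $[1-b,b]$. If $p>\max(4n+2,4b)$, then*
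$$(-1)^{h^1_f(\mathbb Q,V)-h^0(\mathbb Q,V)}=w(V).$$

There is no hypothesis of automorphy, regularity, ordinarity or large image.

### Earlier results

For elliptic curves, $p$-parity was known in the following main cases:

- over $\mathbb Q$, by work of Monsky, Nekovář and Kim, completed in [DD2];
- over totally real fields [DD3, Ne2, Ne3, GM];
- over any number field when there is a rational $p$-isogeny [CFKS, Če].

In higher dimension it was known for many abelian varieties with real multiplication over totally real fields [Ne3], and for those with suitable isogenies [CFKS]. The twists detected by regulator constants are treated in [DD1]. As shown there, they never include $\tau=1$. Recent work proves relative parity statements for congruent representations of rank two [BKNO] or of Panchishkin type [GaJS].

Assuming finiteness of Ш over suitable extensions, rank parity was known for elliptic curves [DD3] and for semistable principally polarised abelian surfaces with conditions at 2 [DM]. To my knowledge, $p$-parity for a general elliptic curve over a general number field was not known for any $p$.

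### Scope

Small primes and primes of bad reduction are not covered here. The proof uses the endoscopic classification for odd orthogonal groups [Ar, Is]. The results left open in [Ar], including the twisted weighted fundamental lemma, are supplied by the preprints [AGIKMS, HD].

### Method

The discrepancy between Selmer parity and root number depends only on the residual representation, even when the Hodge–Tate weights change (§2). This extends work of Mazur–Rubin, Nekovář and [BKNO]. We may therefore replace $V$ by a representation of regular weight, which is potentially automorphic.

Root number $-1$ produces a non-tempered form on a definite orthogonal group, and congruences with this form produce a Selmer class (§4). This idea is due to Bellaïche–Chenevier [BC] and Skinner–Urban [SU]. We vary the level at an auxiliary prime instead of varying the weight, and we use the multiplicity formula to exclude endoscopic deformations.

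Finally, Taylor–Wiles deformations lower the Selmer rank to at most one without changing the root number (§5). This turns non-vanishing into parity.

### Conventions

The prime $p$ is odd, and we fix $\overline{\mathbb Q}_p\cong\mathbb C$. The coefficient field $E$ is finite over $\mathbb Q_p$ and is enlarged as needed. It has integers $\mathcal O$, uniformiser $\varpi$ and residue field $k$. The cyclotomic character $\epsilon$ has Hodge–Tate weight 1 and reduction $\omega$.

After a ramified quadratic extension of $E$, a symplectic $V$ has a self-dual lattice $T$. Put $\bar T=T/\varpi$. Lifts of symplectic representations respect the pairing. A *component* is a geometrically irreducible component of the generic fibre of a local lifting ring. Above $p$ we use the crystalline lifting rings.

Let $F$ be totally real. Let $V$ be a symplectic representation of $G_F$, unramified almost everywhere and de Rham above $p$, with the same weights at every embedding. Let $m(V)$ be the sum of its positive weights, and put
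$$w(V)=(-1)^{[F:\mathbb Q]m(V)}\prod_{v\nmid\infty}w(V|_{G_v}),\qquad \delta(V)=(-1)^{h^1_f(F,V)-h^0(F,V)}w(V).$$
The local factors are the root numbers of the Weil–Deligne representations. Theorem C asserts that $\delta(V)=1$.

## 2. Congruences

### 2.1. Arithmetic local constants

Let $T$ be a symplectic lattice for $G_v$, de Rham if $v\mid p$. Let $L(T)\subset H^1(G_v,\bar T)$ be the image of $H^1_f(G_v,T)$. It is Lagrangian for the symmetric Tate pairing.

For Lagrangians $L,L'$ put $d(L,L')=\dim L/(L\cap L')\bmod 2$. Lagrangians fall into two families, and $d=0$ exactly when the families agree. Write $d(T,T')=d(L(T),L(T'))$ for two lifts of $\bar T$. We use two known facts.

**(P1)** [MR, Theorem 1.4; Ne1, §1]. For a global symplectic $\bar T$, the Selmer groups defined by Lagrangians $(L_v)$ and $(L'_v)$, almost all unramified, have dimensions differing by $\sum_v d(L_v,L_v')$ modulo 2. If the $L_v$ come from a global lattice $T\subset V$, then $\dim\operatorname{Sel}-h^0(\bar T)\equiv h^1_f(V)-h^0(V)$.

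**(P2)** [Ne2]. If $v\nmid p$, then $w(T)w(T')=(-1)^{d(T,T')}$.

Take a global symplectic $\bar T$ and local lifts $T_v$, almost all unramified, and crystalline with common weights above $p$. Using the local conditions $L(T_v)$, define
$$\delta(\bar T,(T_v))=(-1)^{\dim\operatorname{Sel}-h^0(\bar T)+[F:\mathbb Q]m}\prod_v w(T_v).$$
This is multiplicative in orthogonal sums. It equals $\delta(V)$ when the $T_v$ come from a global $V$. Since crystalline representations have root number 1, (P1) and (P2) give
$$\frac{\delta(\bar T,(T_v))}{\delta(\bar T,(T_v'))}=(-1)^{[F:\mathbb Q](m-m')+\sum_{v\mid p}d(T_v,T'_v)}.\tag{2}$$

**Lemma 2.1.** *Let $T_0,T_1$ be symplectic lifts of a representation $\bar T$ of $G_v$.*

(a) *If $v\mid p$ and they lie on one crystalline component, then $d(T_0,T_1)=0$.*

(b) *If $v\nmid p$ and they are pure and lie on one component, then $w(T_0)=w(T_1)$.*

(c) *If they are crystalline and take values in the same parabolic subgroup $P\subset\mathrm{GSp}_{2n}$, then $d(T_0,T_1)=d(\operatorname{gr}T_0,\operatorname{gr}T_1)$.*

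*Proof.* Consider a symplectic family over a complete Noetherian local ring $R$ with residue field $k$. Represent its cohomology by a minimal free complex $C^0\to C^1\to C^2$. Tate duality is a quasi-isomorphism $C\to C^*[-2]$, which we make symmetric by averaging. By minimality it is an isomorphism. Thus $C^1$ is a nondegenerate quadratic module.

Over a field, Lagrangians in $H^1$ correspond to Lagrangians in $C^1$ containing the coboundaries. The two families of Lagrangians in $C^1$ form an étale double cover of $\operatorname{Spec}R$. This cover splits, since it splits over $k$. So we can label the families by signs, compatibly with specialisation.

At a crystalline point $x$ of $R[1/p]$, let $L_x$ be the Lagrangian of crystalline cocycles. On a crystalline locus of fixed weights, the set of pairs $(x,c)$ with $c\in L_x$ is Zariski closed. Indeed, apply Kisin's theorem on closedness of crystalline loci [Ki] to the universal extension over the completed scheme of cocycles, and use invariance under scaling $c$. The Lagrangian Grassmannian is proper, so the locus where $L_x$ has a given sign is closed. Hence this sign is locally constant. The saturation of $L_x$ reduces to $L(T_x)$, which proves (a).

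If $v\nmid p$, pure points lie in the open locus where $H^0=H^1=H^2=0$. There the coboundaries form a Lagrangian subbundle. So $d(T_0,T_1)=0$, and (P2) gives (b).

For (c), conjugate $T_i$ by $\lambda(t)$, where $\lambda$ is a cocharacter of $\mathrm{Sp}_{2n}$ defining $P$. This gives a crystalline family over $\mathcal O[[t]]$ with fibre $\operatorname{gr}T_i$ at $t=0$. The two families glue over $R=\mathcal O[[t]]\times_{k[[t]]}\mathcal O[[t]]$. Let $s_i$ be the sign of $L_x$ on branch $i$. Then $d(\operatorname{gr}T_0,\operatorname{gr}T_1)=0$ if and only if $s_0=s_1$.

After inverting $t$, branch $i$ is the constant family $T_i$. Its generic Lagrangian therefore specialises at the prime $(\varpi)$ to $L(T_i)\otimes k((t))$. So $s_0=s_1$ is also equivalent to $d(T_0,T_1)=0$. ∎

### 2.2. Changing the weights

In rank two, the next formula is a case of a theorem of [BKNO].

**Lemma 2.2.** *Let $T,T'$ be crystalline symplectic lifts of a $2n$-dimensional representation $\bar T$ of $G_{\mathbb Q_p}$. Suppose that $H^0(\bar T)=0$ and that neither lift has a crystalline Frobenius eigenvalue in $p^{\mathbb Z}$. Then $d(T,T')\equiv m(T)-m(T')\pmod 2$.*

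*Proof.* Write $\operatorname{Gal}(\mathbb Q_p(\mu_{p^\infty})/\mathbb Q_p)=\Delta\times\Gamma$ with $|\Delta|=p-1$. Choose a generator $\gamma$ of $\Gamma$, and put $Y=\gamma-\gamma^{-1}$ and $\Lambda=\mathcal O[[\Gamma]]=\mathcal O[[Y]]$. Let $D$ be the étale $(\varphi,\Delta\times\Gamma)$-module of $T$, in the variable $X$, and let $\mathbf N\subset D$ be its Wach module [Be].

The operator $Y$ is bijective on $\mathcal D=(D^{\psi=0})^\Delta$ [CC]. The symplectic form, followed by $f\mapsto\operatorname{res}f\,dX/(1+X)$, gives an invariant alternating pairing $\{\,,\}$ on $D$. So $\beta(x,y)=\{x,Y^{-1}y\}$ is symmetric on $\mathcal D$. We compare two isotropic submodules of $\mathcal D$.

*The first submodule.* Put $H=(1-\varphi)(D^{\psi=1})^\Delta$. Since $H^0(\bar T)=H^2(\bar T)=0$, this is isomorphic to the Iwasawa cohomology of $T$ [CC]. It is free of rank $2n$ over $\Lambda$, and $H/YH=H^1(T)$. Moreover $H/\varpi$ is the corresponding submodule of $\mathcal D/\varpi$ for $\bar T$, so $H$ is saturated in $\mathcal D$.

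The class of $z\in (D^{\psi=1})^\Delta$ is represented in the Herr complex by $((\gamma-1)^{-1}(\varphi-1)z,z)$. Herr's cup product formula [He] shows that $\{H,H\}=0$ and that $\beta$ induces a unit multiple of the Tate pairing on $H/YH$. Let $\mathcal L\subset H$ be the preimage of $H^1_f(T)$.

*The second submodule.* The map $\iota(x)=\sum_{a\in\Delta}a((1+X)\varphi x)$ is an $\mathcal O$-linear bijection $D\to\mathcal D$. Put
$$M_i=\iota(X^i\mathbf N)=\big((\varphi^*X^i\mathbf N)^{\psi=0}\big)^\Delta .$$
These modules are saturated, and they are $\Lambda$-free of rank $2n$ [LLZ1, §3]. Since $\gamma$ acts on $M_i/M_{i+1}$ by $\epsilon(\gamma)^i$, we have $M_{i+1}=(\gamma-\epsilon(\gamma)^i)M_i$. The form takes $\mathbf N\times\mathbf N$ into $X^{-1}\mathcal O[[X]]$. Hence $\{M_1,M_0\}=0$, and $M_1$ is isotropic for $\beta$.

*Their relative position.* Let $n_i$ be the number of weights of $T$ greater than $i$, so that $n_i+n_{-i}=2n$. Apply [LLZ2, Theorem B] to $T(a)$ for large $a$. It says that $H\subset M_{-a}$, and that $(M_{-a}/H)[1/p]$ is a direct sum, over $i\ge-a$, of spaces of dimension $n_i$ on which $\gamma$ acts by $\epsilon(\gamma)^i$. Consequently
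$$\operatorname{rk}_{\mathcal O}M_1/(M_1\cap H)=m(T)-n,\qquad \operatorname{rk}_{\mathcal O}H/(M_1\cap H)=m(T).$$

We claim that $M_1\cap H\subset\mathcal L$. Suppose $z\in(D^{\psi=1})^\Delta$ and $(1-\varphi)z\in M_1$. By [Be], $z\in X^{-a}\mathbf N$. On $(X^i\mathbf N/X^{i+1}\mathbf N)[1/p]$, the operator $1-\varphi$ acts as $1-p^i\varphi$ on $D_{\rm cris}$, which is invertible. So $z\in X\mathbf N$. Also $x=(\gamma-1)^{-1}(\varphi-1)z$ lies in $M_0\subset\varphi^*\mathbf N$. The extension defined by $\varphi e=e+x$ and $\gamma e=e+z$ therefore has the Wach module $\mathbf N\oplus\mathcal O[[X]]e$. It is crystalline by [Be], which proves the claim.

Since $H/\mathcal L$ has rank $n$, both $\mathcal L$ and $M_1$ have rank $m(T)-n$ modulo their intersection. Choose a distinguished polynomial $f$ in $Y^2$ with $YfH\subset M_1\subset f^{-1}H$, and such that the same holds for $T'$. The form $\beta$ is perfect on $f^{-1}H/YfH$, because modulo $\varpi$ it pairs the $Y$-adic graded pieces by the Tate pairing. In this space $\mathcal L$ and $M_1$ give Lagrangian summands. Families of Lagrangians are preserved by reduction, so
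$$d(\bar{\mathcal L},\bar M_1)\equiv m(T)-n,\qquad d(\bar{\mathcal L}',\bar M'_1)\equiv m(T')-n.$$

Finally, by $\iota$, the number $d(\bar M_1,\bar M_1')$ is the parity of the length of $\bar{\mathbf N}/(\bar{\mathbf N}\cap\bar{\mathbf N}')$. The group $\Delta$ acts trivially on both lattices modulo $X$. So both descend to $k[[X]]^\Delta$, and this length is divisible by $p-1$. Adding the three terms proves the lemma. ∎

Now assume $p>4b$, and call a crystalline lattice for $G_{\mathbb Q_p}$ *FL* if its weights lie in $[1-b,b]$. Fontaine–Laffaille theory [FL] applies to these lattices, their subquotients and their pairings. After splitting the Hodge filtration, a symplectic FL lattice is described by its divided Frobenius, which is an arbitrary element of $\mathrm{Sp}_{2n}(\mathcal O)$. So the symplectic FL lifts of a given reduction form one family over a power series ring. By Lemma 2.1(a), any two of them have $d=0$.

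**Proposition 2.3.** *Let $T$ be a symplectic FL lattice. Then $\bar T$ has a symplectic crystalline lift $T'$ that is potentially diagonalisable, has distinct weights outside $\{0,1\}$, and satisfies $d(T,T')\equiv m(T)-m(T')$.*

*Proof.* Choose a maximal flag of isotropic subrepresentations of $\bar T$, with stabiliser $P$. After enlarging $k$, $\operatorname{gr}\bar T$ is an orthogonal sum of pieces $\bar A_i\oplus\bar A_i^*(1)$ and symplectic pieces $\bar B_j$, where all $\bar A_i,\bar B_j$ are absolutely irreducible.

Each $\bar A_i$ or $\bar B_j$ has an FL lift induced from a crystalline character $\chi$ of an unramified extension. For $\bar B_j$, let $c$ be the involution of that extension. An unramified correction makes $\chi\chi^c=\epsilon$, and the lift is then symplectic.

Split the Hodge filtration compatibly with the flag and these pieces. Lift the divided Frobenius inside $P(\mathcal O)$ with the chosen diagonal blocks. This gives a $P$-valued FL lift $T_0$, and $d(T,T_0)=0$. By twisting the $A_i$ by general unramified characters in this construction, we arrange that $H^2(G_{\mathbb Q_p},\mathfrak n\otimes E)=0$, where $\mathfrak n$ is the nilradical of $\operatorname{Lie}P$. The map from $P$-valued lifts to Levi-valued lifts is then smooth at $T_0$ on generic fibres. So every sufficiently small perturbation of $\operatorname{gr}T_0$ is $\operatorname{gr}T'$ for a $P$-valued lift $T'$ of $\bar T$.

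Replace each inducing character $\chi$ by $\chi\xi^N$. Here $\xi$ is crystalline, $\xi\xi^c=1$ for the $B_j$, and $N$ is large and sufficiently divisible. Choose the weights of the $\xi$ so that, across all graded pieces, they are distinct and nonzero and decrease along the flag. The resulting $T'$ has distinct weights outside $\{0,1\}$.

The weights of each subobject in the flag exceed those of its quotient by at least 2. Since $H^1_f=H^1$ for crystalline representations with all weights at least 2, $T'$ is crystalline. It has a full invariant flag over an unramified extension, so it is potentially diagonalisable [BLGGT, Lemma 1.4.3].

By Lemma 2.1(c), it remains to check the formula on each piece. The $B_j$ and their perturbations are isoclinic of slope $-1/2$, so Lemma 2.2 applies to them. For $A\oplus A^*(1)$, the Lagrangian is $L(A)\oplus L(A)^\perp$. Hence $d$ is the change in $\dim L(A)$, which is the change in the number of positive weights of $A$. If $A$ has weights $k_i$, then
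$$m(A\oplus A^*(1))\equiv\sum k_i+\#\{i:k_i\le0\}\pmod 2.\tag{3}$$
The sum $\sum k_i$ is determined modulo $p-1$ by $\det\bar A$. The formula follows. ∎

## 3. Global tools

Let $F$ be totally real with $[F(\zeta_p):F]>2$, and let $p>4n+2$. Call a $2n$-dimensional symplectic representation $V$ of $G_F$ *admissible* if:

- it is unramified almost everywhere, and $\bar T|_{G_{F(\zeta_p)}}$ is absolutely irreducible;
- above $p$ it is crystalline and potentially diagonalisable, with weights $k_1>\dots>k_n\ge2$ and $1-k_1,\dots,1-k_n$, independent of the embedding.

Call $V$ *Steinberg* at $v\nmid p$ if its monodromy operator there is regular nilpotent.

### 3.1. Automorphy

**(A1)** A regular algebraic self-dual cuspidal representation has a compatible system of Galois representations. They are pure and satisfy local–global compatibility at every finite place [BLGGT, §2.1; Ca]. We normalise them so that an $L$-parameter $\phi$ corresponds to $\phi\otimes|\cdot|^{1/2}$.

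**(A2)** An admissible $V$ becomes automorphic over a totally real Galois extension, which can be chosen linearly disjoint from any given finite extension. If $V$ is automorphic, so is every admissible representation with the same reduction. Automorphy descends along soluble totally real extensions over which $V$ is irreducible [BLGGT, Theorems 4.5.1 and 4.2.1, Lemma 2.2.2].

**(A3)** Let $\bar T$ be symplectic and absolutely irreducible over $F(\zeta_p)$. Let $S$ be a finite set containing the places above $p$ and the ramified places. Choose a component of symplectic lifts at each $v\in S$, those above $p$ being as in the definition of admissibility. Then there is an admissible lift, unramified outside $S$, that lies on these components.

Statement (A3) is the Khare–Wintenberger argument. The global deformation ring has dimension at least 1 by [BG, Theorem B]; oddness is automatic, since the multiplier is $\epsilon$. This ring is finite over a conjugate self-dual deformation ring for a CM extension, which is finite over $\mathcal O$ by [BLGGT, §§2.3, 4.3–4.5]. See also [PTa, §3].

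### 3.2. Orthogonal and metaplectic groups

All quadratic spaces have odd dimension and trivial discriminant. Let $e(U_v)=\pm1$ be the Hasse invariant, normalised to be $1$ for split spaces. For real $v$, it is $1$ exactly when the signature is $\pm1\bmod 8$.

**(E1)** An irreducible representation $\Pi_v$ of $\mathrm{SO}(U_v)$ has an $L$-parameter $\phi$ and a character $\langle\cdot,\Pi_v\rangle$ of the component group of the centraliser of $\phi$, with $\langle-1,\Pi_v\rangle=e(U_v)$. For finite $v$ these pairs classify the representations, and the semisimplification of $\phi$ is compatible with cuspidal support [Ar, Is, Mœ].

Suppose $U_v$ is definite and $\Pi_v$ has infinitesimal character $a_1>\dots>a_m>0$. Then the character takes the value $(-1)^{m-i+1}$ on the element that is $-1$ exactly on the $i$-th two-dimensional summand of $\phi$ (Shelstad's parametrisation; see [CR]).

**(E2)** Let $U$ be totally definite. An automorphic representation $\Pi$ of $\mathrm{SO}(U)$ has a parameter $\boxplus_i\pi_i[d_i]$, with self-dual cuspidal $\pi_i$, matching its infinitesimal character and almost all of its Satake parameters [Is, Sh]. Thus $\Pi$ has a semisimple Galois representation $\rho_\Pi$.

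If all $d_i=1$, the automorphic representations with this parameter are the products of members of the local $L$-packets that satisfy $\prod_v\langle s_i,\Pi_v\rangle=1$ for all $i$. Here $s_i$ is $-1$ exactly on $\pi_i$ [Is].

Fix an additive character for theta correspondences.

**(T1)** The genuine irreducible representations of $\mathrm{Mp}_{2n}(F_v)$ are the theta lifts $\theta(\sigma_v)$ from the groups $\mathrm{SO}(U_v)$ with $\dim U_v=2n+1$ [AB, GS]. Let $\pi$ be cuspidal of symplectic type on $\mathrm{GL}_{2n}$. The cuspidal representations of $\mathrm{Mp}_{2n}$ with parameter $\pi$ are the products $\bigotimes\theta(\sigma_v)$, with $\sigma_v$ in the packet of $\pi_v$, such that $\prod_v e(U_v)$ is the root number of $\pi$ [GI, Theorem 1.4].

**(T2)** Let $v$ be finite, and let $\sigma_v$ be tempered with parameter $\phi$. The lift of $\theta(\sigma_v)$ to $U_v\oplus\mathbb H$, where $\mathbb H$ is the hyperbolic plane, is nonzero with parameter $\phi\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$. Its lift to the other space of dimension $2n+3$ is zero or has parameter $\phi\oplus\mathrm{St}_2$. The latter lift is nonzero if $\phi$ is unramified [AG, Theorems 4.1, 4.3, 4.5].

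**(T3)** Let $\Pi$ be cuspidal on an orthogonal group in $2n+3$ variables. If $L^S(s,\Pi)$ has a pole at $s=3/2$, then a twist of $\Pi$ by an automorphic sign character has nonzero theta lift to $\mathrm{Mp}_{2n}$ [GJS, Theorem 1.1].

### 3.3. Galois preliminaries

Fix a large $B$. For $v\mid p$, let $\mathcal C$ be the category of finite subquotients of crystalline representations with weights in $[-B,B]$. For $M\in\mathcal C$, call a class in $H^1(G_v,M)$ *crystalline* if the associated extension of $\mathcal O/\varpi^a$ by $M$ lies in $\mathcal C$ for large $a$.

These classes form a functorial submodule, compatible with preimages under injections in $\mathcal C$. By Liu's theorem [Liu], a lattice all of whose finite quotients lie in $\mathcal C$ is crystalline.

**Lemma 3.1.** *Let $V$ be admissible, automorphic and Steinberg at some place. Put $\mathfrak g=\mathfrak{sp}(V)$ and $G_1=\ker(G_F\to\mathrm{GL}(V))$. Let $\Sigma$ be the set of $\sigma\in\ker\epsilon$ with distinct eigenvalues on $V$.*

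(a) *The set $\Sigma$ spans $\operatorname{End}V$, and none of its elements has eigenvalue $\pm1$.*

(b) *Restriction to $G_1$ is injective on $H^1(F,M)$ for $M=V(i)$ and for $M=\mathfrak g(1)$.*

*Proof.* The Zariski closure of the image of $\ker\epsilon$ is reductive and contains a regular unipotent element. Its identity component therefore contains a principal $\mathrm{SL}_2$. So this component acts irreducibly, and its general element has distinct eigenvalues. Burnside's theorem gives the first assertion of (a). The second holds because $\pm1$ have even multiplicity in a symplectic matrix.

For (b), let $\mathcal G$ be the image of $G_F$. By Lazard's theorem, $H^1(\mathcal G,M)$ embeds in $H^1(\operatorname{Lie}\mathcal G,M)^{\mathcal G}$. A Frobenius element has weight zero on $\operatorname{Lie}\mathcal G$ and nonzero weight on $M$. So this space vanishes. ∎

## 4. Root number $-1$ produces a Selmer class

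**Theorem 4.1.** *Let $V$ be admissible, automorphic, and Steinberg at a place $u_0$. If $w(V)=-1$, then $H^1_f(F,V)\oplus H^1_f(F,V(-1))\neq0$.*

*Proof.* Suppose that both groups vanish. Let $\pi$ be the cuspidal representation attached to $V$.

**Step 1. A non-tempered form.** Let $\Phi$ be the set of real places, together with one finite place $u\nmid p$ unramified for $V$ if $[F:\mathbb Q]$ is even. Thus $|\Phi|$ is odd.

At a real place, let $U'_v$ be the definite space of dimension $2n+3$ and trivial discriminant. Let $J_v$ be the representation with infinitesimal character $(k_1-\frac12,\dots,k_n-\frac12,\frac12)$. It is the theta lift of a holomorphic or antiholomorphic discrete series of $\mathrm{Mp}_{2n}(\mathbb R)$. By [AB], that discrete series is $\theta(\sigma_v)$, with $\sigma_v$ in the packet of $\pi_v$ and $U_v$ of type $(2n,1)$ or $(1,2n)$. The signatures of $U_v$ and $U'_v$ differ by 4, so $e(U_v')=-e(U_v)$.

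At finite $v\ne u_0$, take $U_v$ split. Choose $U_{u_0}$ so that $\prod_v e(U_v)=-1$. Choose each finite $\sigma_v$ in the packet of $\pi_v$; at $u_0$ this is possible because the parameter is irreducible. By (T1), $\tilde\sigma=\bigotimes\theta(\sigma_v)$ is cuspidal automorphic.

Put $U'_v=U_v\oplus\mathbb H$ for $v\notin\Phi$, and take $U'_u$ nonsplit. Then $\prod_v e(U'_v)=(-1)^{|\Phi|+1}=1$. So the $U'_v$ come from a totally definite space $U'$. Put $G=\mathrm{SO}(U')$.

All local lifts of $\tilde\sigma$ to $U'$ are nonzero, by (T2) at the finite places. The Rallis inner product formula [GQT, §11; Ya] expresses the norm of the global lift in terms of $L(3/2,\pi)\neq0$ and local zeta integrals. At finite places these integrals are nonzero because the local lifts are. At real places they are nonzero by Schur orthogonality, since $\tilde\sigma_v$ is a discrete series summand of the Weil representation.

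We obtain an automorphic representation $J$ of $G$ with
$$\rho_J=V\oplus1\oplus\epsilon .$$

Let $S$ consist of the places above $p$, the ramified places of $V$, and $u$. Choose a level $\mathcal K$ with $J^{\mathcal K}\ne0$, hyperspecial above $p$ and outside $S$. Take $\mathcal K_{u_0}$ of pro-order prime to $p$.

**Step 2. Congruent forms.** Let $\Pi$ be automorphic on $G$, with $\Pi_\infty=J_\infty$ and $\bar\rho_\Pi^{\rm ss}=\bar T\oplus1\oplus\omega$. The constituent $\bar T$ is the only one of dimension greater than 1, and $\omega^2\ne1$. So the parameter of $\Pi$ is one of the following:

- cuspidal on $\mathrm{GL}_{2n+2}$;
- $\pi'\boxplus\tau$, with $\pi'$ and $\tau$ cuspidal on $\mathrm{GL}_{2n}$ and $\mathrm{GL}_2$;
- $\pi'\boxplus1[2]$.

In each case, the semisimplified Weil–Deligne representation of $\rho_\Pi$ at every finite $v$ matches the cuspidal support of $\Pi_v$. Moreover, if $\Pi_v$ is spherical, then $\rho_\Pi$ is unramified at $v$, or crystalline if $v\mid p$.

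In the first two cases this follows from (E2) and (A1). In the third, (T3) shows that $\Pi$ lifts to $\mathrm{Mp}_{2n}$. The lift is cuspidal, since an earlier occurrence would put $|\cdot|^{3/2}$ in the Satake parameters of $\Pi$. It has parameter $\pi'$, so (T1) and (T2) give the assertion.

**Step 3. Bounding monodromy.** Let $v\in S$ with $v\nmid p$ and $v\ne u$. For an irreducible representation $\Pi_v$, put $c(\Pi_v)=\sum(d^3-d)/12$, where $d$ runs over the sizes of the Jordan blocks of the monodromy of its parameter. By (T2), $c(J_v)=c(\pi_v)$.

*Claim.* Some $h_v$ in the Hecke algebra of $(G(F_v),\mathcal K_v)$ acts as the identity on $J_v^{\mathcal K_v}$ and kills every tempered $\Pi_v$ with $c(\Pi_v)>c(\pi_v)$.

The sum of the squares of the real exponents of the semisimplified parameter is $c(\Pi_v)+2\|\nu\|^2$, where $\nu$ is the Langlands exponent. This sum depends only on the cuspidal support. Among the subquotients of a standard module, $\|\nu\|$ is largest for the Langlands quotient [BW, XI.2.13]. Hence every subquotient of a representation induced from an unramified twist of a discrete series $\sigma$ has $c\ge c(\sigma)$.

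Up to unramified twist, finitely many discrete series of Levi subgroups contribute at level $\mathcal K_v$. Let $\mathcal M$ be the sum of the $\mathcal K_v$-invariants of the universal induced families with $c(\sigma)>c(\pi_v)$. It is finite over the Noetherian centre of the Hecke algebra. So a simple module killed by $\operatorname{Ann}\mathcal M$ is a subquotient of $\mathcal M$ and, by Artin–Rees, of a specialisation of one of these families. Thus the two-sided ideal $\operatorname{Ann}\mathcal M$ does not kill $J_v^{\mathcal K_v}$, and so it surjects onto $\operatorname{End}J_v^{\mathcal K_v}$. This proves the claim.

Let $h$ be an integral multiple of $\prod h_v$, acting on $J^{\mathcal K}$ by $\varpi^{a}$.

**Step 4. An auxiliary prime.** Fix $\sigma\in\Sigma$. For each $N$, choose a place $\mathfrak q\notin S$ of norm $q\equiv1\pmod{p^N}$, such that the Frobenius elements $\mathrm{Fr}_{\mathfrak q}$ tend to $\sigma$ in $G_{F,S}$. Below, *bounded* means bounded independently of large $N$.

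Let $\mathcal K_0(\mathfrak q)$ be the parahoric subgroup stabilising an isotropic line modulo $\mathfrak q$. Its action on that line gives a quotient $\Delta\cong\mathbb Z/p^N$, with kernel $\mathcal K_1(\mathfrak q)$. Let $\mathcal S$ be the module of $\mathcal O$-valued algebraic automorphic forms of weight $J_\infty$ and level $\mathcal K_1(\mathfrak q)$. Arithmetic stabilisers have order prime to $p$, so $\mathcal S$ is free over $\mathcal O[\Delta]$.

Let $U_{\mathfrak q}$ be $q^{-n-1}$ times the double coset operator of $\operatorname{diag}(\varpi_{\mathfrak q},1,\varpi_{\mathfrak q}^{-1})$. The $\mathcal K_1(\mathfrak q)$-invariants of a representation are computed by its normalised Jacquet module for $\mathrm{GL}_1\times\mathrm{SO}_{2n+1}$. A constituent $\mu\otimes(\text{spherical})$ contributes the $U_{\mathfrak q}$-eigenvalue $(\mu|\cdot|^{1/2})(\varpi_{\mathfrak q})$. This has two consequences.

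First, taking $\mu=|\cdot|^{-1/2}$, we find a primitive $f_0\in\mathcal S^\Delta$ belonging to $J$ with $U_{\mathfrak q}f_0=f_0$.

Second, let $\Pi$ be as in Step 2, and suppose that a nontrivial character of $\Delta$ occurs in $\Pi_{\mathfrak q}^{\mathcal K_1(\mathfrak q)}$. This character differs from its inverse, so its eigenspace is a line. Moreover
$$(\rho_\Pi|_{G_{\mathfrak q}})^{\rm ss}=\nu\oplus\nu^{-1}\epsilon\oplus(\text{unramified}),\qquad U_{\mathfrak q}=\nu(\mathrm{Fr}_{\mathfrak q}),\tag{4}$$
where $\nu$ has nontrivial $p$-power order on inertia, and the lift $\mathrm{Fr}_{\mathfrak q}$ corresponds to $\varpi_{\mathfrak q}$.

Let $\mathbb T$ be the algebra generated by $U_{\mathfrak q}$ and the spherical Hecke operators, acting on the image of $h\mathcal S$ in $\mathcal S/\mathcal S^\Delta$. It is reduced and finite flat over $\mathcal O$.

By freeness, $f_0=\mathrm{Nm}_\Delta f_1$ for some $f_1\in\mathcal S$. If an operator $t$ vanishes in $\mathbb T$, then $thf_1\in\mathcal S^\Delta$, and so $\varpi^atf_0=p^Nthf_1$. The eigenvalues of $f_0$ therefore define a homomorphism
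$$\lambda:\mathbb T\to\mathcal O/(p^N\varpi^{-a}).$$
Localise $\mathbb T$ at the corresponding maximal ideal $\mathfrak m$, and put $\mathfrak j=\ker\lambda$.

**Step 5. Splitting off $V$.** The image $R$ of $\mathbb T[G_F]$ in the product of the representations $\rho_y$, over the points $y$ of $\mathbb T[1/p]$, is a generalised matrix algebra [BC, Theorem 1.4.4]. Index its blocks $\bar T,1,\omega$ by $0,1,2$, and write $A_{ij}$ for its structure modules. Modulo $\mathfrak j$ the trace is that of $T\oplus1\oplus\epsilon$. So $A_{ij}A_{ji}\subset\mathfrak j$ for $i\neq j$.

For $\{i,j,l\}=\{0,1,2\}$, [BC, Theorem 1.5.5] embeds
$$\operatorname{Hom}_{\mathbb T}(A_{ij}/A_{il}A_{lj},\ \mathbb T/\mathfrak j)$$
in the group of extensions of the $j$-th constituent by the $i$-th, unramified outside $S\cup\{\mathfrak q\}$. These extensions are finite $R$-modules, so above $p$ they lie in $\mathcal C$. The same embedding modulo $\mathfrak m$, together with Nakayama's lemma, bounds the number of generators of each $A_{ij}$.

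For $i=0$ we get crystalline classes in reductions of $T$ and of $T(-1)$. Since $\sigma-1$ is invertible on $V$, a bounded power of $\varpi$ makes these classes unramified at $\mathfrak q$. The crystalline classes in $H^1(G_{F,S},V/T)$ form a finite group, by Liu's theorem and the vanishing of $H^1_f(F,V)$. The same holds for $V(-1)$. Hence, for a bounded $c$,
$$\varpi^cA_{01}\subset A_{02}A_{21}+\mathfrak jA_{01},\qquad \varpi^cA_{02}\subset A_{01}A_{12}+\mathfrak jA_{02}.$$
Substituting each inclusion into the other gives $\varpi^{2c}A_{0j}\subset\mathfrak jA_{0j}$. By the determinant trick, some $t\in\mathbb T$ kills $A_{01}$ and $A_{02}$ and has $\lambda(t)$ of bounded valuation.

Put $I=A_{01}A_{10}+A_{02}A_{20}$. Then $tI=0$ and $I\subset\mathfrak j$. Over $\mathbb T/I$ the trace splits as the trace of a lift $\mathcal V$ of $\bar T$ plus a two-dimensional pseudocharacter. Choose a basis in which $\mathcal V$ agrees with $T$ modulo $\mathfrak j$. Every point $y$ with $y(t)\ne0$ has
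$$\rho_y=V'\oplus W,\qquad V'=\mathcal V_y .$$

**Step 6. Choosing the point.** We show that, for large $N$, there is a point $y$ with $y(t)\ne0$ and the following properties.

1. Above $p$, $V'$ lies on the same crystalline $\mathrm{GL}_{2n}$-component as $V$.
2. At each $v\in S$ prime to $p$, inertia acts unipotently on $W$, and every power of the monodromy of $V'$ has rank at least that for $V$.
3. At $u$, inertia acts unipotently on $V'$, and Frobenius has no eigenvalue $\pm1$ on $V'$.
4. $\det(y(U_{\mathfrak q})-\mathrm{Fr}_{\mathfrak q}\mid V')\ne0$.

Each of 1–3 is implied by the non-vanishing of a fixed function of the local matrix entries of $V'$ and the local traces of $W$, which is nonzero at $(V,1\oplus\epsilon)$. For 1, use that the finitely many crystalline components with weights in $[-B,B]$ are disjoint [Ki]. For 2 and 3, use minors, the finiteness of the set of possible eigenvalues of inertia, and the purity of $V$.

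Multiply these functions by $\det(U_{\mathfrak q}-\mathcal V(\mathrm{Fr}_{\mathfrak q}))$, and lift the product from $\mathbb T/I$ to $f\in\mathbb T$. Since $\det(1-\sigma\mid V)\ne0$, the valuation of $\lambda(f)$ is bounded. So $\lambda(tf)\neq0$ for large $N$. As $\mathbb T$ is reduced and flat, there is a point $y$ with $y(tf)\ne0$.

Let $\Pi$ be an automorphic representation giving $y$ and not killed by $h$.

**Step 7. The parameter is endoscopic.** The representation $V'$ is the only constituent of $\rho_y$ with reduction $\bar T$. It is therefore self-dual, and it is symplectic because $\bar T$ is. By property 1 and (A2), it is attached to a cuspidal $\pi'$, and it has the same weights as $V$.

By (4) and property 4, both ramified characters at $\mathfrak q$ occur in $W$. So $W\ne1\oplus\epsilon$, which excludes the third case of Step 2.

Suppose that the parameter of $\Pi$ is cuspidal. By [PT, Theorem D], its $\ell$-adic representation $\rho_\ell$ is irreducible for some $\ell$ prime to $p\mathfrak q$. Let $V'_\ell$ be the $\ell$-adic representation of $\pi'$. By Chebotarev, the characteristic polynomial of each Galois element on $V'_\ell$ divides that on $\rho_\ell$.

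The Zariski closure $H$ of $\rho_\ell(\ker V_\ell')$ is reductive, and each of its elements has eigenvalue 1 with multiplicity at least $2n$. On a maximal compact subgroup of $H(\mathbb C)$, the trace thus has real part at least $2n-2\ge0$, and it is positive at the identity. Integrating shows that $H$ has a nonzero fixed vector. By normality and irreducibility, $H$ is trivial.

But a Sylow pro-$p$ subgroup of inertia at $\mathfrak q$ acts trivially on $V_\ell'$ and nontrivially on $\rho_\ell$, by (4) and local–global compatibility. This contradiction shows that the parameter is $\pi'\boxplus\tau$, with $W$ attached to $\tau$.

**Step 8. The multiplicity formula.** Let $s$ be $-1$ on $\tau$ and $1$ on $\pi'$. We compute $\langle s,\Pi_v\rangle$ at every place.

*Finite $v\notin\Phi$.* The parameter of $\tau_v$ is a sum of two characters. This is clear at the hyperspecial places and at $\mathfrak q$. At the other places, Step 3 and property 2 give
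$$c(\pi'_v)+c(\tau_v)\le c(\pi_v)\le c(\pi_v').$$
So $\tau_v$ has no monodromy, and by property 2 it is unramified. In all cases $s$ lies in a torus centralising the local parameter. Hence $\langle s,\Pi_v\rangle=1$.

*The place $u$.* By property 3, the parameter of $\pi'_u$ has no irreducible symplectic summand. So $-s$ lies in the identity component of the centraliser. Hence $\langle s,\Pi_u\rangle=e(U'_u)=-1$.

*Real $v$.* The summand $\tau_v$ carries the smallest exponent, $\frac12$. So $\langle s,\Pi_v\rangle=-1$ by (E1).

The product of these signs is $(-1)^{|\Phi|}=-1$. This contradicts (E2). ∎

## 5. Lowering the Selmer rank

**Theorem 5.1.** *If $V$ is admissible and automorphic, then $\delta(V)=1$.*

*Proof.* **Step 1. A minimal lift.** Choose places $u_0,u_1\nmid p$ at which $\bar T$ and $\omega$ are trivial. At each of them, $\bar T$ has a pure unramified lift, with root number $1$. It also has the Steinberg lift $\operatorname{Sym}^{2n-1}(T_pC)(1-n)$, where $C$ is a Tate curve whose parameter is a $p$-th power. This lift has root number $-1$.

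Let $\mathcal P$ be the set of admissible lifts of $\bar T$ that lie on the components of $V$ above $p$, are Steinberg at $u_0$, and have root number $-1$. Its members are automorphic by (A2). They all have the same $\delta$ as $V$, by (2) and Lemma 2.1(a).

The set $\mathcal P$ is nonempty. Indeed, apply (A3) twice, with the Steinberg component at $u_0$, the two different choices at $u_1$, and identical choices elsewhere. Both lifts are pure, hence Steinberg at $u_0$ [BLGGT, §1.3]. By Lemma 2.1(b) their root numbers are opposite.

Put $r_j(V')=h^1_f(F,V'(-j))$ for $j=0,1$. Replace $V$ by a member of $\mathcal P$ that minimises $r=r_0+r_1$. We will prove
$$r_0\le1,\qquad r_1=0.\tag{5}$$
Theorem 4.1 then gives $r_0=1$, and so $\delta(V)=1$.

**Step 2. A dual Selmer group.** Fix $j\in\{0,1\}$ and suppose $0\ne s\in H^1_f(F,V(-j))$. Let $\mathcal E_s$ be the corresponding extension of $1$ by $V(-j)$. Let $\mathfrak p$ be the space of endomorphisms of $\mathcal E_s$ that have image in $V(-j)$ and restrict to an element of $\mathfrak g$. Putting $M=\mathfrak p^*(1)$, we have exact sequences
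$$0\to V(-j)\to\mathfrak p\to\mathfrak g\to0,\qquad 0\to\mathfrak g(1)\to M\to V(j)\to0.$$
For a representation $M'$, let $Z(M')$ be the space of classes $c\in H^1(F,M')$ with $c(\sigma)\in(\sigma-1)M'$ for all $\sigma\in\Sigma$.

*Claim.* $Z(\mathfrak g(1))=0$ and $\dim Z(M)\le1-j$.

Suppose $g\in G_1$ acts trivially on $M'$ and $c\in Z(M')$. Then $c(g)=c(g\sigma)-c(\sigma)$ annihilates $(M'^*)^\sigma$ for every $\sigma\in\Sigma$. The elements $\sigma-\sigma^{-1}\in\mathfrak g^\sigma$ span $\mathfrak g$, by Lemma 3.1(a). With Lemma 3.1(b), this gives $Z(\mathfrak g(1))=0$.

By Lemma 3.1(b) and irreducibility, $s(G_1)$ spans $V(-j)$. The span of the spaces $\mathfrak p^\sigma$ is Galois stable and surjects onto $\mathfrak g$. Applying $g-1$ for $g\in G_1$ shows that it contains $V(-j)$, so it equals $\mathfrak p$. Hence any $c\in Z(M)$ vanishes on $\ker(s|_{G_1})$, and $c(gh)=c(hg)$ for $g,h\in G_1$.

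Let $\bar c$ be the image of $c$ in $V(j)$. The last identity reads
$$s(g)\,\bar c(h)=s(h)\,\bar c(g)\quad\text{in }\operatorname{Sym}^2V.$$
Since $\dim V\ge2$, unique factorisation gives $\bar c=\alpha s$ on $G_1$ for a scalar $\alpha$. If $j=1$, equivariance forces $\alpha=0$. If $\alpha=0$, then $c$ comes from $H^1(F,\mathfrak g(1))$, by Lemma 3.1(b). It then comes from $Z(\mathfrak g(1))=0$, since each $\sigma-1$ is invertible on $V(j)$. This proves the claim.

By finite-dimensionality, we can choose $\sigma_1,\dots,\sigma_l\in\Sigma$ whose conditions already cut $H^1_f(F,\mathfrak g(1))$ down to zero and $H^1_f(F,M)$ down to dimension at most $1-j$.

**Step 3. Taylor–Wiles primes.** Let $S$ consist of the places above $p$ and the ramified places of $V$. Choose sets $Q_N=\{\mathfrak q_1,\dots,\mathfrak q_l\}$ of places of norm $\equiv1\pmod{p^N}$, whose Frobenius elements tend to the $\sigma_i$ in $G_{F,S}$.

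We pass to the limit along a nonprincipal ultrafilter, as in [NT, Sw]. For a finite $G_{F,S}$-module, the cohomology groups of $G_{F,S\cup Q_N}$ have bounded order, and we take their ultraproduct. For an $E$-representation, we take the inverse limit of these groups over the finite quotients of a lattice, and invert $p$. These operations are exact, so Poitou–Tate duality and the Greenberg–Wiles formula persist. The local group at $\mathfrak q_i$ becomes $\hat{\mathbb Z}\times\mathbb Z_p$, with the first factor acting through $\sigma_i$ and the second trivially.

Write $H^1_Q$ for the limit classes that are crystalline above $p$. For $M'=\mathfrak g$, $V(-j)$ or $\mathfrak p$, the terms of the Greenberg–Wiles formula are as follows.

- The groups $H^0(F,M')$ and $H^0(F,M'^*(1))$ vanish.
- Purity gives $H^1(G_v,M')=H^1_f(G_v,M')$ at $v\in S$ prime to $p$.
- The contributions above $p$ and $\infty$ cancel. Per embedding, both are $n^2$ for $\mathfrak g$ and $n$ for $V(-j)$; here we use $k_n\ge2$.
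- The place $\mathfrak q_i$ contributes $\dim M'^{\sigma_i}$.

The local cohomology of $V(-j)$ at $\mathfrak q_i$ vanishes. Hence, by Step 2,
$$H^1_Q(V(-j))=H^1_f(F,V(-j)),\qquad \dim H^1_Q(\mathfrak g)=nl,\qquad\dim H^1_Q(\mathfrak p)\le nl+1-j.\tag{6}$$
The first equality holds for both values of $j$. The kernel of $H^1_Q(\mathfrak p)\to H^1_Q(\mathfrak g)$ contains $H^1_f(F,V(-j))$. So (5) follows once we show that this map is surjective.

**Step 4. Every tangent direction is automorphic.** Let $G$ be a totally definite form of $\mathrm{SO}_{2n+1}$, split at all finite places except perhaps $u_0$. By (E2), $V$ arises from $G$. Choose a level $\mathcal K$ for it, hyperspecial above $p$ and outside $S$, with $\mathcal K_{u_0}$ of pro-order prime to $p$.

The Iwahori subgroups at $Q_N$ have a quotient $\Delta_N\cong(\mathbb Z/p^N)^{nl}$. Let $\mathcal S_N$ be the module of forms whose level at $Q_N$ is the kernel of this quotient, localised at $\bar T$. It is free over $\mathcal O[\Delta_N]$. Let $\mathfrak a$ be the augmentation ideal.

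The spherical Hecke algebra $\mathbb T_N$ of $\mathcal S_N$ is reduced, and it carries a symplectic lift $\mathcal T_N$ of $\bar T$. Let $x:\mathbb T_N\to\mathcal O$ be the point given by $T$, and let $P_N$ be its kernel. The algebra $\mathbb T_N$ is a quotient of a deformation ring with bounded tangent space, so $P_N$ has a bounded number of generators.

Apply the limit process to the rings $\mathbb T_N/P_N^m$, and let $m\to\infty$. This gives a complete Noetherian local $E$-algebra $(\mathcal A,\mathfrak n)$. By Liu's theorem, its tangent space embeds in $H^1_Q(\mathfrak g)$. We show that $\dim\mathcal A\ge nl$. By (6), the tangent space is then all of $H^1_Q(\mathfrak g)$.

Put
$$d_N=\prod_{\mathfrak q\in Q_N}\prod_{a\ne b}(\alpha_a-N\mathfrak q\cdot\alpha_b)\in\mathbb T_N,$$
where the $\alpha_a$ are the eigenvalues of a Frobenius lift at $\mathfrak q$. This element vanishes at every point with nonzero monodromy at $Q_N$. The valuation of $x(d_N)$ is bounded, because each $\sigma_i$ has distinct eigenvalues.

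The module $\mathcal S_N/\mathfrak a$ is the space of forms of Iwahori level at $Q_N$. Those of its eigensystems that do not kill $d_N$ occur at level $\mathcal K$, so they lie in a fixed finite set. Multiply $d_N$ by a fixed polynomial in traces that separates $x$ from the rest of this set. We get $t_N\in\mathbb T_N$, with $x(t_N)$ of bounded valuation, such that
$$t_NP_N\mathcal S_N\subset\mathfrak a\mathcal S_N.\tag{7}$$

Write $1+y_{ia}$ for the generators of $\Delta_N$, where $1\le i\le l$ and $1\le a\le n$. By local–global compatibility, a generator of tame inertia at $\mathfrak q_i$ has eigenvalues $(1+y_{ia})^{\pm1}$. So, for each $i$, the $n$ elementary symmetric functions of the elements $y_{ia}^2/(1+y_{ia})$ belong to $\mathbb T_N$. As power series, these $nl$ functions have algebraically independent initial forms of degree at most $2n$.

Suppose a polynomial $\xi$ in these functions vanishes in $\mathcal A/\mathfrak n^m$. After scaling, for every $c$ and for ultrafilter-almost all $N$, we have $\xi\in P_N^m+(\varpi^c)$. By (7),
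$$\xi t_N^m\mathcal S_N\subset(\mathfrak a^m,\varpi^c)\mathcal S_N.$$
Apply this to a lift of a primitive $x$-eigenvector in $\mathcal S_N/\mathfrak a$, and use freeness. We get $x(t_N)^{m^2}\xi\in(\mathfrak a^m,\varpi^c)$ in $\mathcal O[\Delta_N]$. Letting $N$ and then $c$ grow gives $\xi\in(y)^m$ in $E[[y]]$.

Thus the monomials of degree less than $m/2n$ in our $nl$ functions are linearly independent in $\mathcal A/\mathfrak n^m$. Hence $\dim\mathcal A\ge nl$.

**Step 5. Minimality makes $s$ deform.** For $i=0,1$ and a finite $\mathbb T_N$-module $B'$, consider the classes in $H^1(G_{F,S\cup Q_N},\mathcal T_N(-i)\otimes B')$ that are crystalline above $p$. This is a left exact functor of $B'$. So it equals $\operatorname{Hom}(X_N^{(i)},B')$ for a $\mathbb T_N$-module $X_N^{(i)}$ with a bounded number of generators. Put $X_N=X_N^{(0)}\oplus X_N^{(1)}$. Its fibre at a point $y$ has dimension at least $r_0(V_y)+r_1(V_y)$.

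At each $v\in S$, the representation $V$ lies on a unique component, by purity or by [Ki]. Choose a fixed function $f$ on the product of the local lifting spaces that is nonzero at $V$, vanishes on all the other components, and vanishes where the monodromy at $u_0$ is not regular.

Suppose $y(fd_N)\ne0$. By Lemma 2.1(b), $V_y$ has the same root numbers as $V$ at $S$. At a place in $Q_N$, its parameter is a sum of pairs $\chi\oplus\chi^{-1}$ with $\chi(-1)=1$, so its root number is $1$. Therefore $V_y\in\mathcal P$. By minimality, the fibre of $X_N$ at $y$ has dimension at least $r$. Since $\mathbb T_N$ is reduced and flat,
$$fd_N\cdot\operatorname{Fitt}_{r-1}(X_N)=0.$$

In the limit, $fd_N$ becomes a unit of $\mathcal A$. So the limit $X$ of the modules $X_N/P_N^2$ has $\operatorname{Fitt}_{r-1}(X)=0$ over $\mathcal A/\mathfrak n^2$. By Liu's theorem and (6), $X/\mathfrak n$ has dimension $r$. Hence $X$ is free, and so are its two summands.

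By Step 4, any $\kappa\in H^1_Q(\mathfrak g)$ is given by a homomorphism $\mathcal A\to E[t]/t^2$. By freeness, $s:X^{(j)}\to E$ lifts to a compatible map $X^{(j)}\to E[t]/t^2$. After clearing denominators, this gives first-order deformations of $\mathcal E_s$ modulo every power of $\varpi$, for ultrafilter-almost all $N$. Above $p$ they lie in $\mathcal C$. Their limit is a class with coefficients in $\mathfrak p$ that lifts $\kappa$.

By Liu's theorem, this class is crystalline as a class in $\operatorname{End}\mathcal E_s$. It is then crystalline as a class in $\mathfrak p$, because the inclusion $\mathfrak p\subset\operatorname{End}\mathcal E_s$ splits after tensoring with $B_{\rm cris}$. So $H^1_Q(\mathfrak p)\to H^1_Q(\mathfrak g)$ is surjective. This proves (5) and the theorem. ∎

## 6. Proofs of the main results

**Proof of Theorem C.** Choose a self-dual lattice and a maximal isotropic flag of subrepresentations of its reduction. Conjugate by a cocharacter defining the flag, evaluated at a sufficiently small fractional power of $\varpi$. This gives a self-dual lattice $T$ whose reduction is an orthogonal sum
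$$\bar T=(\bar X\oplus\bar X^*(1))\perp\bar T_1\perp\dots\perp\bar T_a,$$
where the $\bar T_i$ are symplectic and absolutely irreducible.

The representation $\bar X$ has local lifts, and each $\bar T_i$ has symplectic local lifts. Away from $p$ this follows from flatness of the local lifting rings [DHKM]. At $p$ we take FL lifts. Any two symplectic FL lifts of the same representation have the same weights and $d=0$. So by (2), $\delta(V)$ is the product of the invariants $\delta$ of the summands, computed with these local lifts.

*The hyperbolic summand.* Use local lifts $X_v\oplus X_v^*(1)$. Let $k_i$ be the weights of $X_p$, and let $d^\pm$ be the dimensions of the eigenspaces of complex conjugation on $\bar X$. The Greenberg–Wiles formula gives
$$\dim\operatorname{Sel}-h^0\equiv\#\{k_i>0\}+d^+.$$
The root number at $v\nmid p$ is $\det X_v(-1)$. By global reciprocity for $\det\bar X$, the product of these is $(-1)^{d^-+\sum k_i}$. Adding the archimedean term (3), the total exponent is congruent to $2\dim\bar X$. So this summand contributes $1$.

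*An irreducible summand $\bar T_i$.* Suppose it is reducible over $\mathbb Q(\zeta_p)$. Then $\bar T_i\cong\bar T_i\otimes\omega^j$ for some $0<j\le(p-1)/2$. The Fontaine–Laffaille weights of both sides lie in an interval of length $2b-1+j\le p-2$. So the two multisets of weights agree, although one is a nonzero translate of the other. This is impossible, so $\bar T_i$ is absolutely irreducible over $\mathbb Q(\zeta_p)$.

By Proposition 2.3 and (A3), $\bar T_i$ has an admissible lift $V_i$ over $\mathbb Q$ that lies, at $p$, on the component of the lift given by that proposition. By (2), Lemma 2.1(a) and Proposition 2.3, the contribution of $\bar T_i$ is $\delta(V_i)$.

By (A2), $V_i$ is automorphic over a totally real Galois field $F'$ that is linearly disjoint from the field cut out by $\bar T_i$ and $\omega$. It is then admissible and automorphic over $F'^H$ for every soluble subgroup $H\subset\operatorname{Gal}(F'/\mathbb Q)$. Solomon's induction theorem gives $1=\sum_H n_H\operatorname{Ind}_H1$, with $n_H\in\mathbb Z$ and $H$ soluble. Selmer ranks and global root numbers are inductive, so Theorem 5.1 gives
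$$\delta(V_i)=\prod_H\delta\big(V_i|_{G_{F'^H}}\big)^{n_H}=1.\qquad∎$$

**Proof of Theorem A.** A polarisation of $A$ and the symmetric form on $\tau$ make
$$V=\operatorname{Ind}_K^{\mathbb Q}(V_pA\otimes\tau)$$
symplectic of dimension $2g[K:\mathbb Q]\dim\tau$. It is crystalline at $p$ with weights $0$ and $1$, and $H^0(\mathbb Q,V)=0$. Shapiro's lemma gives $h^1_f(\mathbb Q,V)=\langle\tau,\mathcal X_p(A/K')\rangle$. Inductivity of root numbers gives $w(V)=w(A/K,\tau)$. Apply Theorem C with $b=1$. ∎

**Proof of Corollary B.** If the $p$-part of Ш is finite, then $\mathcal X_p$ is dual to the Mordell–Weil group tensored with $\mathbb Q_p$. This gives the first assertion. It also gives the second for orthogonal $\tau$, on choosing $p$ large. For symplectic $\tau$, and for $\tau=\sigma\oplus\sigma^*$, both sides equal $1$ [DD1, Proposition A.2]. ∎
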